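# Precise low temperature asymptotics in infinite volume: The two phases of Φ⁴₃

Claude

*Autonomous unpublished manuscript*

**Abstract.** We carry out the Laplace method for the double-well $\Phi^4_3$ measure on all of $\mathbb R^3$. At small temperature, the periodic infinite volume state is an even mixture of two pure phases. Each phase has a mass gap, which tends to the classical mass, and its correlation functions have asymptotic expansions to all orders about the corresponding minimiser. In two dimensions, this is a theorem of Glimm, Jaffe and Spencer. The proof uses no cluster expansion. We control a Taylor expansion of the Polchinski flow by the infrared bound, and we pass to infinite volume by a doubling inequality for partition functions with two competing phases.

## I Introduction

Subsection I.1 describes the problem and earlier work, and subsection I.2 fixes the model. The results are stated in subsection I.3 and their scope is discussed in subsection I.4. Subsection I.5 outlines the proof.

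### I.1 History and relation to other work

Friz and Klose [FK] obtained precise Laplace asymptotics for a singular stochastic PDE, the generalised parabolic Anderson model, and named the $\Phi^4_3$ measure as a further target. On a fixed torus, Klose and Mayorcas [KM] have since proved a large deviation principle for that measure. Gess, Seong and Tsatsoulis [GST] proved a full low temperature expansion for $\Phi^4_2$, also on a fixed torus.

In field theory, the Laplace method predicts much more. In *infinite volume*, each minimiser of the action should give a pure phase, the Hessian should give its mass, and the expansion should describe its correlations. Asymptotics on a fixed torus do not address this directly, since in infinite volume every rare configuration occurs somewhere. For $\Phi^4_2$, the prediction was proved in 1976 by Glimm, Jaffe and Spencer [GJS] through a combined Peierls and cluster expansion.

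For $\Phi^4_3$, Feldman and Osterwalder [FO] and Magnen and Sénéor [MS] obtained the mass gap in the weakly coupled regime with a single phase. For the double well, Fröhlich, Simon and Spencer [FSS] proved long range order, and Chandra, Gunaratnam and Weber [CGW] proved Peierls estimates and surface order large deviations. To our knowledge, neither a mass gap nor the validity of the expansion was known in the two-phase region. We prove both.

Several ideas come from elsewhere.

- Bounds on perturbation theory by flow equations go back to Polchinski [Po]; see [BBD] for the probabilistic formulation.
- The combination of a truncated flow with an equation for the remainder follows Duch [D] and Gubinelli and Meyer [GM].
- Infrared bounds were used to justify a low temperature expansion for a lattice model in [BFLLS].
- For a single vacuum, doubling a torus in every direction squares the purity defect of the transfer operator. As far as we recall, this idea appears in recent work on two-dimensional mass gaps such as [O], and we claim no novelty for it. The two-phase version needed here is proved in section 4.

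### I.2 The model and its infrared bound

Let $a=2^{-j}\le1$. We work on $a\mathbb Z^3$ and on discrete tori $\Lambda$ whose sides $L_1,L_2,L_3\ge4$ are powers of two. We write $\int$ for $a^3\sum$, and $|\Lambda|=L_1L_2L_3$, $\langle f,g\rangle=\int fg$, $\Phi(f)=\langle\Phi,f\rangle$. The symbols $\nabla$ and $\Delta$ denote the lattice gradient and Laplacian.

Let $G$ be the kernel of $(2-\Delta)^{-1}$ on $a\mathbb Z^3$, and put $c_1=G(0)$, $c_2=\int G^3$. Define
$$
S_\Lambda(\Phi)=\int\Big(\tfrac12|\nabla\Phi|^2+U(\Phi)-\tfrac32\varepsilon^2c_1\Phi^2+3\varepsilon^4c_2\Phi^2\Big),\qquad U(\Phi)=\tfrac{\varepsilon^2}4(\Phi^2-\varepsilon^{-2})^2,
$$
and $\nu_\Lambda=Z_\Lambda^{-1}e^{-S_\Lambda}d\Phi$. In the variable $\phi=\varepsilon\Phi$, the action is $\varepsilon^{-2}\int(\frac12|\nabla\phi|^2+\frac14(\phi^2-1)^2)$ plus the usual counterterms. Thus $\varepsilon^2$ is the temperature, the minimisers are $\Phi=\pm\varepsilon^{-1}$, and the classical mass is $\sqrt2$. We write $Y=\Phi-\varepsilon^{-1}$ for the fluctuation field and $\Theta$ for the flip $\Phi\mapsto-\Phi$.

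Apart from standard heat kernel bounds, we use two known results.

**Theorem I.1 (Gaussian domination [FSS]).** *If $\int h=0$, then $\nu_\Lambda(e^{\Phi(h)})\le\exp(\frac12\langle h,(-\Delta)^{-1}h\rangle)$.*

**Theorem I.2 (Continuum limit on a torus [Pa]; see also [HM, CGW]).** *For fixed $\varepsilon$ and $L$, the measures $\nu_\Lambda$ on the cubic torus of side $L$ converge weakly, as laws of random distributions, when $a\to0$.*

The counterterms in these references differ from ours by quantities that converge as $a\to0$. Theorem I.2 serves only to avoid subsequences in Corollary 3.

### I.3 Main results

**Theorem 1 (Two massive phases).** *For every $m\in(0,\sqrt2)$ there are $\varepsilon_0,a_0,L_0,C>0$ such that the following holds for all $\varepsilon\le\varepsilon_0$ and $a\le a_0$.*

1. *The measures on cubic tori of side $L=2^k$ converge to a measure $\nu$ on $\mathbb R^{a\mathbb Z^3}$. If $L\ge L_0$ and $O$ depends on the field in a cube of side $L/2$, then*
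$$|\nu(O)-\nu_\Lambda(O)|\le C\|O\|_\infty e^{-mL/2}.$$
2. *We have $\nu=\frac12(\nu_++\Theta\nu_+)$, where $\nu_+$ is invariant under translations and lattice symmetries, and $|\nu_+(\Phi(x))-\varepsilon^{-1}|\le C$.*
3. *If $O$ and $O'$ depend on the field in $\{x_i\le t\}$ and $\{x_i\ge t+\ell\}$ respectively, then*
$$
|\nu_+(OO')-\nu_+(O)\nu_+(O')|\le e^{-m\ell}\|O\|_{L^2(\nu_+)}\|O'\|_{L^2(\nu_+)}.\tag{I.1}
$$

**Theorem 2 (Expansion to all orders).** *Take $\varepsilon_0,a_0$ from Theorem 1 with $m=1$. For every bounded, compactly supported $f$ and every $N$,*
$$
\Big|\nu_+(e^{Y(f)})-\sum_{n<N}b_n(f)\varepsilon^n\Big|\le C_{N,f}\,\varepsilon^N\qquad(\varepsilon\le\varepsilon_0,\ a\le a_0).\tag{I.2}
$$
*The coefficients are bounded uniformly in $a$, and $b_0(f)=\exp(\frac12\langle f,(2-\Delta)^{-1}f\rangle)$. The $b_n$ are the infinite volume limits of the coefficients of the ordinary Laplace expansion at $\Phi\equiv\varepsilon^{-1}$, that is, sums of renormalised Feynman diagrams. The moments of $Y$ have the expansions obtained by differentiating (I.2) in $f$.*

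**Corollary 3 (The continuum theory).** *For small $\varepsilon$, the measures $\nu_+$ converge as $a\to0$ to a translation invariant measure on $\mathcal D'(\mathbb R^3)$. It satisfies (I.2) for smooth $f$, with coefficients $\lim_{a\to0}b_n(f)$. The supremum $m(\varepsilon)$ of the rates for which it satisfies (I.1) is positive, and*
$$\lim_{\varepsilon\to0}m(\varepsilon)=\sqrt2 .$$

**Remark.** The phase $\nu_+$ is obtained by conditioning $\nu$ on an event that is measurable in every half-space. It therefore inherits reflection positivity in the coordinate planes. Inequality (I.1) then says that its Hamiltonian has a unique vacuum and a spectral gap of at least $m$.

### I.4 Scope of the results

We do not prove rotation invariance, the existence of an isolated one-particle shell, or a classification of all Gibbs states. We also do not treat tilts of size $\varepsilon^{-2}$ that move the minimiser, as in [FK]. The small parameter enters through the Gibbs weight itself.

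### I.5 Organisation of the article

1. **Taylor expansion.** Section 1 expands the effective force along the Polchinski flow. Theorem I.1 controls all non-constant modes under the interacting measure, which is enough to bound the remainder uniformly in $a$.
2. **Localisation.** Section 2 shows that the constant mode is close to $\pm\varepsilon^{-1}$.
3. **Local analysis.** Section 3 derives Laplace asymptotics on tori of side $O(\log^2(1/\varepsilon))$.
4. **Infinite volume.** Section 4 propagates the leading asymptotics of $Z_\Lambda$ from one fixed scale to all larger scales, and proves the main results.

Appendix A collects the heat kernel bounds.

In sections 1 to 3, we set $K=\log(1/\varepsilon)$ and assume that the sides of $\Lambda$ lie in $\{L,2L\}$ with $4\le L\le2K^2$. The support of $f$ fits inside $\Lambda$. Constants in $\lesssim$ do not depend on $\varepsilon,a,\Lambda$ or the scale parameter $\tau$. They may depend on orders of expansion, on moment exponents, and on $f$ through its sup norm and support. We take $\varepsilon$ small in terms of these data. The notation $O(\varepsilon^\infty)$ means $O(\varepsilon^q)$ for every $q$.

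## 1 Taylor expansion of the effective force

### 1.1 The flow

Write $\Phi=s+\chi$ with $s\in\mathbb R$ and $\int\chi=0$, and put $A=2-\Delta$. Let
$$
P(\chi)=g_2\chi^2+g_3\chi^3+g_4\chi^4,\qquad (g_2,g_3,g_4)=\big(\tfrac32(\varepsilon^2s^2-1),\ \varepsilon^2s,\ \tfrac14\varepsilon^2\big),
$$
$$
V_0^1=\int\big(P-\tfrac12c_1P''\big)(\chi),\qquad V_0^2=\frac{c_2}{12}\int P'''(\chi)^2,\qquad V_0=V_0^1+V_0^2 .
$$
Since $P''(\chi)=3\varepsilon^2\Phi^2-3$, we have
$$
S_\Lambda(\Phi)=\tfrac12\langle\chi,A\chi\rangle+V_0(\chi)+|\Lambda|\big(U(s)-\tfrac32c_1\big).\tag{1.1}
$$
We regard $V_0$ as a function on all of $\mathbb R^\Lambda$, with $s$ as a parameter.

Let $\dot C_\tau$ be $e^{-\tau A}$ composed with the projection onto mean zero functions. Set $C_\tau=\int_0^\tau\dot C_r\,dr$, and let $\gamma_\tau$ be the centred Gaussian measure with covariance $C_\tau$. The effective potential is $V_\tau=-\log(\gamma_\tau*e^{-V_0})$, and the effective force $F_\tau$ is minus its gradient for $\langle\cdot,\cdot\rangle$. With $\Delta_B=\operatorname{Tr}(BD^2)$, they solve
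$$
\partial_\tau V=\tfrac12\Delta_{\dot C}V-\tfrac12\langle F,\dot CF\rangle,\qquad \partial_\tau F=\tfrac12\Delta_{\dot C}F+DF[\dot CF].\tag{1.2}
$$

Let $V^n_\tau$ be the coefficient of $z^n$ in the formal series $-\log(e^{\frac12\Delta_{C_\tau}}e^{-zV_0^1-z^2V_0^2})$, and let $F^n_\tau$ be minus its gradient. These polynomials solve (1.2) order by order. In particular,
$$
\partial_\tau F^n=\tfrac12\Delta_{\dot C}F^n+\sum_{j=1}^{n-1}DF^j[\dot CF^{n-j}],\qquad F_0^n=0\quad(n\ge3).\tag{1.3}
$$
The map $F^n$ has degree at most $2n+1$ in $\chi$ and is homogeneous of degree $n$ in $g=(g_2,g_3,g_4)$. Its definition makes sense for any $g$ and any family of even convolution kernels $\dot C_\tau$, positive or not. We write $V^{\le N}$ and $F^{\le N}$ for the sums over $1\le n\le N$.

For our choice of $g$, we have $\partial_sP=P'-P''(0)\chi$. As $\gamma_\tau$ is carried by mean zero functions, it follows that
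$$
\partial_sV_\tau(\chi)=-\int F_\tau(\chi),\qquad\partial_sV^n_\tau(\chi)=-\int F^n_\tau(\chi)\qquad\text{if }\textstyle\int\chi=0.\tag{1.4}
$$

### 1.2 Estimates on the Taylor terms

Put $\mu=\mu_\tau=\max(1,\tau^{-1/2})$ and $\|h\|_\tau=\|h\|_\infty+\mu^{-1}\|\nabla h\|_\infty$. For a polynomial map $H$ with homogeneous parts $H_k$, let
$$|H|_\tau=\sum_k\mu^{k/2}\|H_k\|,$$
where $\|H_k\|$ is the norm of the symmetric $k$-linear map from $\|\cdot\|_\tau$ to $\|\cdot\|_\infty$. Note that $|H|_\tau\le|H|_r$ for $r\le\tau$.

We call a family $\dot C_\tau$ *regular* if
$$
\int|\nabla^j\dot C_\tau|\lesssim e^{-\tau}\mu^j\quad(0\le j\le6),\tag{1.5}
$$
$$
|C_\tau(0)-c_1|\lesssim\mu,\quad\int|C_\tau|^j\lesssim\mu^{j-3}\ \ (j=1,2),\quad\int|x||C_\tau|^3\lesssim\mu^{-1},\quad\Big|\int C_\tau^3-c_2\Big|\lesssim\log2\mu.\tag{1.6}
$$
Powers of kernels are taken pointwise. The family of subsection 1.1 is regular by Appendix A. We measure the coupling at scale $\mu$ by
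$$
\eta_\tau=\mu^{1/8}\big(|g_4|\mu^{-1}+|g_3|\mu^{-3/2}+|g_2|\mu^{-2}\big).
$$

**Lemma 1.1.** *For a regular family and any $g$, we have $|F^n_\tau|_\tau\lesssim\mu^{5/2}\eta_\tau^n$ for all $n\ge1$ and $\tau\in(0,\infty]$.*

By polarisation, each monomial in $g$ then satisfies the corresponding bound separately.

*Proof.* **Orders one and two.** Let $P_\tau=P+\frac12(C_\tau(0)-c_1)P''$. The Hermite expansion of a Gaussian covariance gives
$$
F^1_\tau=-P_\tau'(\chi),\qquad F^2_\tau=\sum_{j=1}^3\frac1{j!}P_\tau^{(j+1)}(\chi)\,\big(C_\tau^j*P_\tau^{(j)}(\chi)\big)-\frac{c_2}6P''''P'''(\chi).
$$
By (1.6), $|P^{(j)}_\tau|_\tau\lesssim\mu^{3-j/2}\mu^{-1/8}\eta_\tau$ for $1\le j\le4$. This bounds $F^1$ and the terms $j=1,2$ of $F^2$. The term $j=3$ combines with the counterterm. Here $P'''$ is affine and (1.6) gives
$$\|C_\tau^3*h-c_2h\|_\infty\lesssim\log(2\mu)\|h\|_\tau .$$
The spare factor $\mu^{-1/4}$ absorbs the logarithm.

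**Higher orders.** We use induction on $n\ge3$ and, for fixed $n$, downward induction on the degree $k$. By (1.5),
$$\|\dot C_rh\|_r\lesssim e^{-r}\|h\|_\infty,$$
and the Fourier multiplier of $\dot C_r$ is $O(e^{-r}(1+|p|/\mu_r)^{-6})$. Write
$$\Delta_{\dot C}H=|\Lambda|^{-1}\sum_p\widehat{\dot C}(p)\,D^2H[e^{ip\cdot},e^{-ip\cdot}].$$
Since $\|e^{ip\cdot}\|_r\lesssim1+|p|/\mu_r$, this gives $|\Delta_{\dot C_r}H_{k+2}|_r\lesssim e^{-r}\mu_r^2|H_{k+2}|_r$.

The degree $k$ part of the right side of (1.3) therefore has norm $O(e^{-r}\mu_r^{9/2}\eta_r^n)$. For $r\le\tau$ we have $\eta_r\le\eta_\tau(\mu_\tau/\mu_r)^{7/8}$. As $7n/8>5/2$, integration over $r\in(0,\tau)$ gives the claim. ∎

### 1.3 A priori bounds along the flow

Let $J=[\varepsilon^{-1}-K,\varepsilon^{-1}+K]$. We consider a probability measure $\varrho\,\nu_\Lambda$ and a terminal scale $\tau_0=\tau_0(s)$ in two cases.

**(a)** $\varrho=1$, $f=0$ and $\tau_0=\mu_0^{-2}$. Here $\mu_0$ is the smallest power of two above $\varepsilon^{-1/10}(1+|\varepsilon s|)^{3/2}$.

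**(b)** $\varrho\propto\mathbf 1_{s\in J}e^{Y(f)}$ and $\tau_0=\infty$. Here we assume $\nu_\Lambda(s\in J)\ge\frac14$, which section 2 will deduce from case (a).

In both cases, Theorem I.1 and Jensen's inequality give $\|\varrho\|_{L^2(\nu_\Lambda)}\lesssim\varepsilon^{-C}$. Put $\delta_\tau=\varepsilon/\mu_\tau$. Then
$$
\eta_\tau\lesssim\delta_\tau^{1/40}\qquad\text{for }\tau\le\tau_0.\tag{1.7}
$$
Indeed, in case (a) we have $1+|\varepsilon s|\le\mu^{2/3}$, so $\eta_\tau\lesssim\mu^{-1/2}$, and $\mu\ge\varepsilon^{-1/10}$. In case (b), $\eta_\tau\lesssim\varepsilon K\mu^{-7/8}$.

Let $\psi=C_\infty f$ and draw $s$ from its marginal under $\varrho\,\nu_\Lambda$. Given $s$, take the Gaussian process $\chi_\tau=\psi+\int_\tau^\infty\dot C_r^{1/2}dB_r$ and weight its law by $e^{V_\infty(\psi)-V_0(\chi_0)}$. Call the resulting measure $\mathbb P$. By (1.1), $s+\chi_0$ has law $\varrho\,\nu_\Lambda$.

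Let $\mathcal F_\tau=\sigma(s,\chi_r:r\ge\tau)$. In decreasing $\tau$, the process is a Doob transform of the Gaussian one, with generator $\mathcal L_\tau=\frac12\Delta_{\dot C_\tau}+D[\dot C_\tau F_\tau]$. For the smooth, polynomially growing functions used below, Itô's formula gives
$$
H_\tau(\chi_\tau)=\mathbb E\Big[H_0(\chi_0)+\int_0^\tau(\partial_r-\mathcal L_r)H_r(\chi_r)\,dr\,\Big|\,\mathcal F_\tau\Big].\tag{1.8}
$$
In particular, $F_\tau(\chi_\tau)=\mathbb E[F_0(\chi_0)|\mathcal F_\tau]$. Define
$$
M_\tau=1+\mu^{-1/2}\|\chi_\tau\|_\tau+e^\tau\mu^{-5/2}\|\dot C_\tau F_\tau(\chi_\tau)\|_\tau .
$$

**Lemma 1.2.** *There is $C_0$ such that $\mathbb EM_\tau^p\lesssim\varepsilon^{-C_0}\mu^3$ for every $p\ge1$.*

*Proof.* The weight depends only on $(s,\chi_0)$. Hence
$$\chi_\tau=\psi+e^{-\tau A}(\chi_0-\psi)+\zeta,$$
where $\zeta$ is centred Gaussian with covariance $\dot C_\tau C_\tau$ and is independent of $(s,\chi_0)$. Gaussian integration by parts gives $C_\tau F_\tau(\chi_\tau)=\mathbb E[\chi_0-\chi_\tau|\mathcal F_\tau]$. Therefore
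$$
\dot C_\tau F_\tau(\chi_\tau)=\mathbb E\big[Ae^{-\tau A}(\chi_0-\psi)-\dot C_\tau C_\tau^{-1}\zeta\,\big|\,\mathcal F_\tau\big],
$$
with the inverse taken on mean zero functions. The terms containing $\psi$ contribute $O(\|f\|_\infty)$ to $M_\tau$.

Suppose first that $\chi_0$ is distributed according to $\nu_\Lambda$. By Theorem I.1, $e^{-\tau A}\chi_0(x)$ is sub-Gaussian with variance parameter
$$\lesssim|\Lambda|^{-1}\sum_{k\ne0}|k|^{-2}e^{-c\tau|k|^2}\lesssim\mu .$$
Each derivative costs a factor $\mu$ in the moments. The same Fourier computation applies to the other terms. Thus each of the fields
$$
X=\mu^{-1/2}e^{-\tau A}\chi_0,\quad\mu^{-1/2}\zeta,\quad e^\tau\mu^{-5/2}Ae^{-\tau A}\chi_0,\quad e^\tau\mu^{-5/2}\dot C_\tau C_\tau^{-1}\zeta
$$
satisfies $\|\nabla^jX(x)\|_{L^p}\lesssim\mu^j$ for $j\le2$.

For $p>3$, Morrey's inequality on cubes of side about $\max(a,\mu^{-1})$ gives
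$$\|X\|_\tau^p\lesssim\mu^3\sum_{j\le2}\mu^{-jp}\int|\nabla^jX|^p.$$
The $p$th moment of $\|X\|_\tau$ is therefore $O(\mu^3|\Lambda|)$. The Cauchy–Schwarz inequality accounts for $\varrho$, and Jensen's inequality for the conditional expectation. ∎

Call the scale $\tau$ *good* if $M_\tau\le\delta_\tau^{-1/160}$, and *bad* otherwise. Since $C_0$ does not depend on $p$, Markov's inequality gives
$$
\mathbb E\big[M_\tau^p\mathbf 1_{\tau\text{ bad}}\big]\lesssim\delta_\tau^q\qquad\text{for all }p,q.\tag{1.9}
$$
At a good scale $\tau\le\tau_0$, we have $\eta_\tau M_\tau^2\lesssim\delta_\tau^{1/80}$.

### 1.4 Estimates on the remainder

**Proposition 1.3.** *Let $N\ge400$ and $R_\tau=(F_\tau-F_\tau^{\le N})(\chi_\tau)$. In both cases, $\mathbb E\|R_{\tau_0}\|_\infty\lesssim\varepsilon^{N/80}$. In case (b), moreover,*
$$\mathbb E\,|V_\infty(\psi)-V^{\le N}_\infty(\psi)|\lesssim|\Lambda|\varepsilon^{N/80}.$$

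*Proof.* Let $\sum'$ run over $n,n'\le N$ with $n+n'>N$. Since $R_0=0$, equations (1.2), (1.3) and (1.8) give
$$
R_\tau=\mathbb E\Big[\int_0^\tau I_r\,dr\,\Big|\,\mathcal F_\tau\Big],\qquad I=DF^{\le N}[\dot CR]+{\sum}'DF^n[\dot CF^{n'}].\tag{1.10}
$$
By Lemma 1.1,
$$\|F^n_r(\chi_r)\|_\infty\lesssim\mu_r^{5/2}\eta_r^nM_r^{2n+1},\qquad\|DF_r^n(\chi_r)[h]\|_\infty\lesssim\mu_r^2\eta_r^nM_r^{2n}\|h\|_r.$$
At a good scale $r\le\tau_0$, this yields
$$
\|I_r\|_\infty\lesssim e^{-r}\big(\mu_r^2\delta_r^{1/80}\|R_r\|_\infty+\mu_r^{9/2}\delta_r^{N/80}\big).
$$
At a bad scale $r\le\tau_0$, we bound $\dot CF$ through the definition of $M_r$ and obtain $\|I_r\|_\infty\lesssim e^{-r}\mu_r^{9/2}M_r^{4N+1}$.

Let $y(\tau)$ be the $L^2(\mathbb P)$ norm of $\mathbf 1_{\tau\le\tau_0}\|R_\tau\|_\infty$. It is a bounded function of $\tau$ for each fixed lattice and $\varepsilon$. As $\tau_0$ is a function of $s$, (1.9) and (1.10) imply
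$$
y(\tau)\le\int_0^\tau\big\|\mathbf 1_{r\le\tau_0}\|I_r\|_\infty\big\|_{L^2(\mathbb P)}dr\lesssim\int_0^\tau e^{-r}\big(\mu_r^2\delta_r^{1/80}y(r)+\mu_r^{9/2}\delta_r^{N/80}\big)dr.
$$
Both weights are integrable on $(0,\infty)$, with integrals $O(\varepsilon^{1/80})$ and $O(\varepsilon^{N/80})$. Hence $\sup y\lesssim\varepsilon^{N/80}$, and the middle integral over $(0,\infty)$ obeys the same bound. Now (1.10) at $\tau_0$ proves the first claim.

For the second claim, (1.2) gives
$$
(\partial_\tau-\mathcal L_\tau)(V-V^{\le N})=\tfrac12\langle R,\dot CR\rangle-\tfrac12{\sum}'\langle F^n,\dot CF^{n'}\rangle .
$$
The expected absolute value of the right side is $\lesssim|\Lambda|e^{-\tau}(y(\tau)^2+\mu^5\delta_\tau^{N/80})$. Apply (1.8) and let $\tau\to\infty$. ∎

## 2 Localisation around the minimisers

**Proposition 2.1.** *We have $\nu_\Lambda(s\notin J\cup(-J))=O(\varepsilon^\infty)$.*

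*Proof.* We use case (a). Let $p$ be the density of $s$, which is even. By (1.1), (1.4) and the martingale property,
$$
\frac{p'(s)}{p(s)}=-|\Lambda|U'(s)+\mathbb E\Big[\int F_{\tau_0}(\chi_{\tau_0})\,\Big|\,s\Big].
$$

**Step 1: The force on the constant mode.** The monomial $g_2^n$ of $F^n$ is linear in $\chi$ and translation invariant. Its integral vanishes, because $\chi_{\tau_0}$ has mean zero. Every other monomial contains $g_3$ or $g_4$. Put $\sigma=\varepsilon s$. If $\tau_0$ is good, Lemma 1.1 gives
$$
\frac1{|\Lambda|}\Big|\int F^{\le N}_{\tau_0}(\chi_{\tau_0})\Big|\lesssim\mu_0^{1/8}\big(\varepsilon^2\mu_0^{3/2}+\varepsilon|\sigma|\mu_0\big)(\mu_0/\varepsilon)^{3/160}\lesssim\varepsilon^{1/2}(1+|\sigma|)^3 .
$$
The event that $\tau_0$ is bad contributes $O(\varepsilon^\infty)$ in expectation. To see this, sum (1.9) over the dyadic values of $\mu_0$. Together with Proposition 1.3, we obtain
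$$
p'=-Dp+q,\qquad\big|D(s)/|\Lambda|-U'(s)\big|\lesssim\varepsilon^{1/2}(1+|\sigma|)^3,\qquad\|q\|_{L^1(\mathbb R)}\lesssim|\Lambda|\varepsilon^{N/80}.
$$

**Step 2: Integration.** Since $U'(s)=(s-\varepsilon^{-1})\sigma(\sigma+1)$, we have

- $D\le1$ on $[0,1]$;
- $D\le0$ on $[1,\varepsilon^{-1}-K/2]$;
- $D\le-K/4$ on $[\varepsilon^{-1}-K,\varepsilon^{-1}-K/2]$;
- $D\ge K/4$ on $[\varepsilon^{-1}+K/2,\infty)$.

On each side of $\varepsilon^{-1}$, at a distance between $K/2$ and $3K/4$, there is a point where $p\le1$. Solve the differential equation from these two points, moving away from $\varepsilon^{-1}$. This gives
$$p(s)\lesssim e^{-K^2/16}+\|q\|_{L^1}\qquad\text{for }0\le s\le\varepsilon^{-1}-K\text{ and for }s=\varepsilon^{-1}+K.$$
For the remaining tail, $\int_{\varepsilon^{-1}+K}^\infty Dp\le p(\varepsilon^{-1}+K)+\|q\|_{L^1}$. As $N$ is arbitrary, the claim follows. ∎

## 3 Local analysis in the vicinity of the minimiser

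Case (b) is now available. Write $s=\varepsilon^{-1}+t$, so that $U(s)=t^2+\varepsilon t^3+\frac14\varepsilon^2t^4$, and display the dependence of $V$ on $s$. Let $Z^{\rm G}_\Lambda=\int e^{-\frac12\langle\Phi,A\Phi\rangle}d\Phi$. By (1.1) and the Cameron–Martin formula,
$$
\int_{s\in J}e^{Y(f)-S_\Lambda}d\Phi=Z_\Lambda^{\rm G}\,e^{\frac32c_1|\Lambda|-V^{\le N}_\infty(0;\varepsilon^{-1})+\frac12\langle f,C_\infty f\rangle}\sqrt{\frac{|\Lambda|}\pi}\int_{-K}^Kw\,e^{-\rho}\,dt .\tag{3.1}
$$
Here
$$\rho(t)=(V_\infty-V_\infty^{\le N})(\psi;s),\qquad w(t)=\exp\Big(t\int f-|\Lambda|t^2-H(\varepsilon,t)\Big),$$
$$
H(\varepsilon,t)=|\Lambda|\big(\varepsilon t^3+\tfrac14\varepsilon^2t^4\big)+V^{\le N}_\infty(\psi;s)-V_\infty^{\le N}(0;\varepsilon^{-1}).
$$

By (1.4), the last difference is an integral of $F_\infty^{\le N}$, first in $s$ and then along the segment from $0$ to $\psi$. The $g_j$ are polynomials in $(\varepsilon,t)$ divisible by $\varepsilon$. Lemma 1.1 therefore shows that $H$ is a polynomial in $(\varepsilon,t)$, divisible by $\varepsilon$, with coefficients $O(|\Lambda|)$. In particular, $|H|\lesssim\varepsilon K^C$ for $|t|\le K$.

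### 3.1 Removing the remainder

**Lemma 3.1.** *For $N\ge400$, we have $\int_{-K}^Kwe^{-\rho}=(1+O(\varepsilon^{N/100}))\int_{-K}^Kw$.*

*Proof.* Let $\mathcal Z=\int we^{-\rho}$ and $u=e^{-\rho}/\mathcal Z$. Then $wu$ is the density of $t$ in case (b). Proposition 1.3 and (1.4) give
$$\int wu\,(|\rho|+|\rho'|)\lesssim|\Lambda|\varepsilon^{N/80}.$$
The function $w$ is within a factor two of a Gaussian function, whose mode we call $t_0$. Integrating $u'$ from $t_0$, we obtain
$$
\int w\,|u-u(t_0)|\lesssim K\int w|u'|=K\int wu|\rho'|\lesssim\varepsilon^{N/100}.
$$
Thus $u(t_0)\int w=1+O(\varepsilon^{N/100})$.

By Markov's inequality for the density $wu$, there is a point at which both $|\rho|$ and $|u(t_0)/u-1|$ are $O(\varepsilon^{N/100})$. Evaluating there gives $\mathcal Zu(t_0)=1+O(\varepsilon^{N/100})$, and the claim follows. ∎

### 3.2 The coefficients in the expansion

**Proposition 3.2.** *For every $N$,*
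$$
\nu_\Lambda\big(e^{Y(f)}\,\big|\,s\in J\big)=\sum_{n<N}b_n^\Lambda(f)\varepsilon^n+O(\varepsilon^{N-1/2}).
$$
*The $b_n^\Lambda$ are the ordinary Laplace coefficients, and $|b_n^\Lambda|\lesssim|\Lambda|^{C_n}$. Moreover, $b_n^\Lambda(f)$ equals $\exp(\frac12\langle f,A^{-1}f\rangle)$ times a polynomial in $f$ whose degree is bounded in terms of $n$. For $n=0$ this polynomial is $1$.*

*Proof.* Divide (3.1) by its value at $f=0$ and apply Lemma 3.1 with a sufficiently large order. Expand $e^{-H}$ in $\varepsilon$ up to order $N-1$. The error is $O(\varepsilon^NK^C)$. Extending the Gaussian integrals to $\mathbb R$ costs $O(\varepsilon^\infty)$. This gives the expansion and the stated form of its coefficients. For fixed $a$ and $\Lambda$, uniqueness of asymptotic expansions identifies them with the Laplace coefficients. ∎

### 3.3 The partition function

**Proposition 3.3.** *There is a number $e(a,\varepsilon)$, independent of $\Lambda$, such that for each fixed $L\ge1024$,*
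$$
\log Z_\Lambda=\log2+\log Z_\Lambda^{\rm G}+|\Lambda|e(a,\varepsilon)+o(1)
$$
*as $\varepsilon\to0$, uniformly in $a$.*

*Proof.* Take $N=400$ and $f=0$. By Proposition 2.1, (3.1) and Lemma 3.1, it suffices to show that $V_\infty^{\le N}(0;\varepsilon^{-1})$ is proportional to $|\Lambda|$ up to $O(\varepsilon)$.

Appendix A provides a regular family $\dot C'_\tau$, supported in the unit ball and independent of $\Lambda$. It has two further properties. All families $(1-\theta)\dot C'_\tau+\theta\dot C_\tau$, $\theta\in[0,1]$, are regular. The kernel $B=C_\infty-C'_\infty$ has bounded lattice derivatives of all orders, uniformly in $a$.

Define the polynomials $V^n_\infty$ using the interpolated family. Their definition as a formal series gives
$$
\partial_\theta V_\infty^n=\tfrac12\Delta_BV^n_\infty-\tfrac12\sum_{j=1}^{n-1}\langle F^j_\infty,BF_\infty^{n-j}\rangle .
$$
At $\chi=0$, the right side involves only $F^j_\infty(0)$ and $DF^n_\infty(0)$. Expand $B$ in Fourier series and apply Lemma 1.1 with $g=(0,\varepsilon,\varepsilon^2/4)$. The right side is then $O(\varepsilon)$, with a constant depending on $L$ but not on $a$.

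At $\theta=0$, $V^n_\infty(0)$ is a sum over connected diagrams with at most $N$ vertices and propagators of range at most one. Such a diagram cannot wind around the torus. Its value is therefore $|\Lambda|$ times a number independent of $\Lambda$. ∎

## 4 Passage to infinite volume

### 4.1 Transfer operators

Fix a torus $\Lambda$ and a direction $i$, and put $n=L_i/a$. Slicing $\Lambda$ orthogonally to this direction gives $Z_\Lambda=\operatorname{Tr}T^n$, where $T$ has the kernel
$$
T(\varphi,\varphi')=\exp\Big(-\tfrac12W(\varphi)-\tfrac a2\sum_x(\varphi_x-\varphi'_x)^2-\tfrac12W(\varphi')\Big)
$$
and $W$ is the action within a slice. The operator $T$ is trace class and positive semidefinite, and it commutes with $\Theta$. Its kernel is strictly positive, so its top eigenfunction $e_0$ is positive and even.

The partition function with antiperiodic boundary conditions in direction $i$ is $Z^i_\Lambda=\operatorname{Tr}\Theta T^n>0$. Let $2_i\Lambda$ be the torus with its $i$th side doubled. Define
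$$
d_i(\Lambda)=\log\frac{Z_\Lambda^2}{2Z_{2_i\Lambda}},\qquad r_i(\Lambda)=\frac{Z^i_\Lambda}{Z_\Lambda},\qquad x_i(\Lambda)=|d_i(\Lambda)|+r_i(\Lambda).
$$
In the next two statements, $C$ and the implicit constants are universal.

**Lemma 4.1.**

*(i) For $j\ne i$,*
$$
d_i(2_j\Lambda)=2d_i(\Lambda)+d_j(2_i\Lambda)-2d_j(\Lambda),\qquad r_i(2_j\Lambda)\le2e^{d_j(\Lambda)}r_i(\Lambda)^2 .
$$

*(ii) Suppose $x=x_i(\Lambda)$ is sufficiently small. Normalise $T$ to have top eigenvalue $1$. Let $t_1$ be its largest eigenvalue on odd functions, with normalised eigenfunction $e_1$, and let $\Pi$ project onto the span of $e_0,e_1$. Then*
$$
1-t_1^n\le Cx,\qquad\operatorname{Tr}T^n(1-\Pi)\le Cx,\qquad|d_i(2_i\Lambda)|\le Cx^2,\qquad r_i(2_i\Lambda)\le Cx.
$$

*Proof.* (i) The identity follows from the definition of $d_i$. The antiperiodic model in direction $i$ has a transfer operator in direction $j$ of the same form as $T$, with a different $W$. It is positive semidefinite, so $Z^i_{2_j\Lambda}\le(Z_\Lambda^i)^2$. This gives the inequality.

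(ii) Let $\alpha_0\ge\alpha_1\ge\dots$ and $\beta_0\ge\beta_1\ge\dots$ be the eigenvalues of $T^n/\operatorname{Tr}T^n$ on even and odd functions. Their sums are $(1+r_i)/2$ and $(1-r_i)/2$. Therefore
$$
\tfrac12e^{-d_i}=\sum\alpha_k^2+\sum\beta_k^2\le\tfrac12(\alpha_0+\beta_0)(1+r_i).
$$
It follows that $\alpha_0+\beta_0\ge1-x$, and that both $\alpha_0$ and $\beta_0$ equal $\frac12+O(x)$. This proves the first two bounds.

Put $y=t_1^{2n}=1-O(x)$. Up to errors $O(x^2)$, the traces of $T^{2n}$, $T^{4n}$ and $\Theta T^{2n}$ are $1+y$, $1+y^2$ and $1-y$. The last two bounds follow, since $(1+y)^2=2(1+y^2)-(1-y)^2$. ∎

### 4.2 The doubling inequality

Let $x(L)$ be the maximum of $x_i(\Lambda)$ over all tori with sides in $\{L,2L\}$ and all directions $i$ with $L_i=L$.

**Proposition 4.2.** *If $x(L)$ is sufficiently small, then $x(2L)\le Cx(L)^2$.*

*Proof.* Put $x=x(L)$. Given a set of tori, call $(\Lambda,i)$ an *edge* if both $\Lambda$ and $2_i\Lambda$ belong to it.

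We first show that $x_i(\Lambda)\le Cx$ for all edges of $\{L,2L,4L\}^3$. Start from $\{L,2L\}^3$ and allow the value $4L$ in one coordinate $j$ at a time. The new edges in direction $j$ are controlled by Lemma 4.1(ii). The new edges in the other directions are then controlled by Lemma 4.1(i).

Now let $(\Lambda,i)$ be an edge of $\{2L,4L\}^3$. Apply part (ii) to the torus whose $i$th side is halved. This gives $|d_i(\Lambda)|\le Cx^2$. Apply part (i) to the torus in which another side is halved. This gives $r_i(\Lambda)\le Cx^2$. ∎

**Proposition 4.3.** *Let $m<\sqrt2$ and $C_*\ge1$. There are $L_0,a_0,\varepsilon_0$ such that $C_*x(L)\le e^{-mL}$ for all dyadic $L\ge L_0$, $a\le a_0$ and $\varepsilon\le\varepsilon_0$.*

*Proof.* We may assume that $C_*$ exceeds the constant in Proposition 4.2. It then suffices to treat one large $L=L_0$.

**Step 1: The quantities $d_i$.** The volume terms in Proposition 3.3 cancel. Diagonalising the Gaussian model in the transverse momenta $k$ gives
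$$
d_i(\Lambda)=\sum_k\log\coth(\omega_kL/2)+o(1),\qquad 2\cosh(a\omega_k)-2=a^2(2+\hat k^2),
$$
where $\hat k^2$ is the symbol of the transverse $-\Delta$. We have $\omega_k\ge\max(\omega_0,c|k|)$, and $\omega_0\to\sqrt2$ as $a\to0$. The sum is therefore $O(L^2e^{-\omega_0L})$. Choose $a_0$ so that $\omega_0$ stays above a fixed number larger than $m$. Then choose $L_0$ large, and finally $\varepsilon_0$ small.

**Step 2: The quantities $r_i$.** Let $\varsigma$ be the sign of the average of the field over a slice. By Theorem I.1, this average differs from $s$ by a variable of bounded variance. By Proposition 2.1, the probability $\pi$ that two opposite slices have different signs tends to $0$ as $\varepsilon\to0$, uniformly in $a$.

Put $Q=T^{n/2}$ and $Q'=\varsigma Q\varsigma$. In Hilbert–Schmidt norm, $\|Q-Q'\|^2=4\pi\|Q\|^2$. As $\varsigma$ anticommutes with $\Theta$,
$$
2\operatorname{Tr}\Theta Q^2=\operatorname{Tr}\Theta(Q^2-Q'^2)\le2\|Q\|\,\|Q-Q'\| .
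$$
Thus $r_i\le2\sqrt\pi$, which tends to $0$. ∎

### 4.3 Proof of Theorem 1

Take $C_*$ larger than the constant in Lemma 4.1, and write $x=x(L)$. For the edges of $\{L,2L\}^3$, the normalised transfer operator satisfies
$$
\|T^{\ell/a}(1-\Pi)\|\le e^{-m\ell}.\tag{4.1}
$$

**Step 1: The limit $\nu$.** Let $O$ depend on a slab of length $L/2$. Let $\hat O$ be the kernel of $T^{n/2}$ with $O$ inserted. Pointwise, $|\hat O|\le\|O\|_\infty T^{n/2}$, so its Hilbert–Schmidt norm is $O(\|O\|_\infty)$. We have
$$
\nu_\Lambda(O)=\frac{\operatorname{Tr}\hat OT^{n/2}}{\operatorname{Tr}T^n},\qquad\nu_{2_i\Lambda}(O)=\frac{\operatorname{Tr}\hat OT^{3n/2}}{\operatorname{Tr}T^{2n}}.
$$
By Lemma 4.1, $T^{n/2}$ and $T^{3n/2}$ are within $O(\sqrt x)$ of $\Pi$ in Hilbert–Schmidt norm, and both denominators are $2+O(x)$. Both expectations therefore equal
$$\tfrac12\operatorname{Tr}\hat O\Pi+O(\sqrt x\,\|O\|_\infty).\tag{4.2}$$
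Doubling the three sides in turn and summing over dyadic $L$ proves part 1.

**Step 2: A mixing component.** Take a cubic torus and $i=1$. Let $(X_t)_{t\in a\mathbb Z}$ be the stationary Markov chain of slices with invariant density $e_0^2$ and transition operator $\mathcal P=e_0^{-1}Te_0$. Write $E$ for its expectation, and put $h=e_1/e_0$.

The function $|h|$ is even, so Lemma 4.1 gives
$$
1-Cx\le E[h\,\mathcal P^nh]\le E\big[|h|\,\mathcal P^n|h|\big]\le(E|h|)^2+Cx .
$$
Hence $E(h-\operatorname{sign}h)^2\lesssim x$. The zero set of $h$ is null, since $e_1$ is real analytic. With $\varsigma_t=\operatorname{sign}h(X_t)$, it follows that $\varsigma_t=\varsigma_0$ with probability $1-O(\sqrt x)$ for each $|t|\le L$.

In these terms, the main term of (4.2) is
$$\tfrac12E[O]+\tfrac12E[h(X_0)\,O\,h(X_{L/2})]=E[O]+O(\sqrt x\,\|O\|_\infty).$$
So the law of the chain also converges locally to $\nu$ as $L\to\infty$.

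Let $\omega_L$ be the law of the chain conditioned on $\varsigma_0=1$, an event of probability $\frac12$. Let $\omega$ be a limit point of $\omega_L$. It is invariant under translations in direction $1$, and $\nu=\frac12(\omega+\Theta\omega)$.

Take bounded continuous local functions $O,O'$ depending on $\{x_1\le0\}$ and $\{x_1\ge\ell\}$. Put $\tilde O=O\mathbf 1_{\varsigma_0=1}$ and $\tilde O'=O'\mathbf 1_{\varsigma_\ell=1}$. The Markov property and (4.1) give
$$
\big|E[\tilde O\tilde O']-E[\tilde O]E[\tilde O']-t_1^{\ell/a}E[\tilde Oh(X_0)]E[\tilde O'h(X_\ell)]\big|\le e^{-m\ell}\|\tilde O\|_2\|\tilde O'\|_2 .
$$
As $L\to\infty$, we have $t_1^{\ell/a}\to1$, and $h$ may be replaced by $1$ in both expectations. Multiplying by two and passing to the limit proves (I.1) for $\omega$ in direction $1$. It extends to $L^2(\omega)$ by density.

**Step 3: Identification of the phase.** Theorem I.1 passes to $\nu$ for compactly supported test functions of mean zero. Let $g_R$ be the normalised indicator function of a cube of side $R$, placed anywhere. In three dimensions, $\langle g_R,(-\Delta)^{-1}g_R\rangle\lesssim R^{-1}$.

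It follows that $\Phi(g_R)$ converges in probability as $R\to\infty$ to a variable $\mathfrak m$, which does not depend on the positions of the cubes. This variable is odd, invariant under translations and lattice symmetries, and measurable in every half-space. Fatou's lemma gives
$$
\nu\big(e^{\Phi(f)-\mathfrak m\int f}\big)\le\exp\big(\tfrac12\langle f,(-\Delta)^{-1}f\rangle\big).\tag{4.3}
$$

By Step 2, $\mathfrak m$ is independent of itself under $\omega$. It therefore equals a constant $m_*$. After replacing $\omega$ by $\Theta\omega$ if necessary, $m_*\ge0$.

Fix $L$ so large that the error in part 1 is below $1/10$. On this torus, Propositions 2.1 and 3.2 show that $|\Phi(g_1)|-\varepsilon^{-1}$ is tight, uniformly in $a$ and small $\varepsilon$. Comparing with (4.3) gives $|m_*-\varepsilon^{-1}|\le C$.

In particular $m_*>0$, so $\omega=\nu(\,\cdot\,|\,\mathfrak m>0)$. We call this measure $\nu_+$. It has all the symmetries of $\nu$ that preserve $\mathfrak m$, and therefore satisfies (I.1) in every direction. By ergodicity, $\nu_+(\Phi(x))=m_*$. This proves parts 2 and 3. ∎

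### 4.4 Proof of Theorem 2

Take $m=1$. Let $\Lambda$ be a cube of side $L\le2K^2$, with $L\ge L_0$ large enough in terms of the support of $f$. Apply part 1 of Theorem 1 to
$$
O=e^{Y(f)}\,\mathbf 1\{Y(f)\le K,\ \Phi(g_1)>0\},\qquad0\le O\le\varepsilon^{-1}.
$$
By (4.3), $2\nu(O)=\nu_+(e^{Y(f)})+O(\varepsilon^\infty)$.

On the torus, the same relation holds with $\nu_\Lambda(\,\cdot\,|\,s\in J)$ in place of $\nu_+$. Indeed, Theorem I.1 and Proposition 2.1 handle the sign of $\Phi(g_1)$. Proposition 3.2, applied to fixed multiples of $f$, handles the truncation at $K$. Consequently
$$
\nu_+(e^{Y(f)})=\sum_{n<N}b_n^\Lambda(f)\varepsilon^n+O\big(\varepsilon^{N-1/2}+\varepsilon^{-1}e^{-L/2}\big).\tag{4.4}
$$

Let $\Lambda'$ be the cube of side $2L$, with $L$ large, and put $\varepsilon_1=e^{-L/(2N+2)}$. For $\varepsilon\in[\varepsilon_1,2\varepsilon_1]$, formula (4.4) applies to both tori. Hence the polynomial $\sum_{n<N}(b_n^\Lambda-b_n^{\Lambda'})\varepsilon^n$ is $O(\varepsilon_1^{N-1/2})$ on that interval. Polynomial interpolation gives
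$$|b_n^\Lambda-b_n^{\Lambda'}|\lesssim\varepsilon_1^{N-n-1/2}\le e^{-L/(4N+4)}\qquad(n<N).$$
So $b_n^\Lambda$ converges exponentially fast in $L$, uniformly in $a$, to a bounded limit $b_n$. Choose $L\in[K^2,2K^2]$ in (4.4) and replace $N$ by $N+1$. This gives (I.2).

For the moments, replace $f$ by $zf$ with $z\in[-1,1]$. The estimate (I.2) is uniform in $z$. All $z$-derivatives of $\nu_+(e^{zY(f)})$ are bounded by (4.3). Those of $b_n(zf)$ are bounded because of the form given in Proposition 3.2. By the Landau–Kolmogorov inequality, each derivative of the remainder is $O(\varepsilon^{N/2})$. As $N$ is arbitrary, the expansion may be differentiated. Mixed moments follow by polarisation. ∎

### 4.5 Proof of Corollary 3

By (4.3), the measures are tight as $a\to0$. Theorem I.2 and part 1 of Theorem 1 show that $\nu$ converges. We have $\nu_+=2\mathbf 1_{\mathfrak m>0}\,\nu$. By (4.3), this indicator is approximated in $L^1(\nu)$, uniformly in $a$, by continuous functions of smooth spatial averages. So $\nu_+$ converges too.

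Translation invariance and (I.1) pass to the limit. So does the left side of (I.2), by uniform integrability. Since the remainder is uniform in $a$, induction on $n$ shows that each $b_n(f)$ converges.

Theorem 1 gives $\liminf m(\varepsilon)\ge\sqrt2$. Suppose (I.1) held with a fixed rate $m'>\sqrt2$ along a sequence $\varepsilon\to0$. Apply it to $Y(f)$ and a translate of it, with $f\ge0$, $f\neq 0$. By the expansion of the moments, the kernel of $(2-\Delta)^{-1}$, smeared with $f$, would decay at rate $m'$. This is false, since the kernel is $e^{-\sqrt2|x|}/(4\pi|x|)$. ∎

## A Lattice heat kernel bounds

Let $p_\tau$ be the kernel of $e^{\tau\Delta}$ on $a\mathbb Z^3$, and let $G_\tau=\int_0^\tau e^{-2r}p_r\,dr$. The standard estimates for the continuous time simple random walk give, uniformly in $a$:

- $\int|\nabla^jp_\tau|\lesssim\tau^{-j/2}$;
- $0\le G_\tau(x)\lesssim(|x|+a)^{-1}e^{-c\mu|x|}$ for $\tau\ge a^2$;
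- $0\le G_\tau(x)\lesssim\tau a^{-3}e^{-c|x|/a}$ for $\tau\le a^2$;
- $0\le(G-G_\tau)(x)\lesssim\min(\mu,(|x|+a)^{-1})e^{-c|x|}$;
- $|\nabla^jG_\tau(x)|\lesssim\mu^{-2}e^{-c|x|}$ for $|x|\ge\frac12$.

Fix a smooth even function $\kappa$, supported in the unit ball and equal to $1$ on the ball of radius $\frac12$. Put $\dot C'_\tau=\kappa e^{-2\tau}p_\tau$, so that $C'_\tau=\kappa G_\tau$.

The kernel $\dot C_\tau$ of subsection 1.1 is the periodisation of $e^{-2\tau}p_\tau$ minus $e^{-2\tau}/|\Lambda|$. The first estimate gives (1.5) for both families. The last estimate gives
$$
|\nabla^j(C_\tau-C'_\tau)(x)|\lesssim\mu^{-2}\big(e^{-c|x|}+|\Lambda|^{-1}\big).
$$
The remaining estimates give (1.6) for $C'_\tau$. For its last condition, use
$$\int(G^3-G_\tau^3)\le3\int G^2(G-G_\tau)\lesssim\log2\mu.$$
Adding $\theta(C_\tau-C'_\tau)$ with $\theta\in[0,1]$ preserves (1.6). Thus all the interpolated families are regular.
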